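\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}

\title{Packing almost all of the trees\\ in the tree packing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $T_1,T_2,\dots,T_n$ be trees such that $T_i$ has $n-i+1$ vertices. Gy\'arf\'as conjectured that they pack into $K_n$. Balogh and Palmer packed the first $\frac1{10}n^{1/4}$ of them into $K_{n+1}$, and Janzer and Montgomery packed the first $cn$ into $K_n$ for a small constant $c>0$. We show that the first $(1-o(1))n$ trees pack into $K_n$, with no assumption on their degrees or structure. It follows that all $n$ trees pack into a complete graph on $(1+o(1))n$ vertices. The main external tool is a theorem of Ehard, Glock and Joos on hypergraph matchings.
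\end{abstract}

\section{Introduction}

Graphs $G_1,G_2,\dots,G_t$ \emph{pack} into a graph $H$ if $H$ contains pairwise edge-disjoint copies of them. Our subject is the tree packing conjecture (TPC) of Gy\'arf\'as (see \cite{GyLe}). We list the trees from largest to smallest.

\begin{conj}\label{tpc}
If $T_1,T_2,\dots,T_n$ are trees and $T_i$ has $n-i+1$ vertices, then they pack into $K_n$.
\end{conj}

Gy\'arf\'as and Lehel \cite{GyLe} settled the case in which every tree is a path or a star (see also Zaks and Liu \cite{ZaLi}) and the case in which at most two trees are not stars. Bollob\'as \cite{Bo} packed the $n/\sqrt2$ smallest trees. He observed that the Erd\H os--S\'os conjecture, which is now a theorem (see \cite{RiSc}), raises this number to $\sqrt3n/2$.

The largest trees are harder to pack. Hobbs, Bourgeois and Kasiraj \cite{HoBoKa} packed the three largest, and Bollob\'as \cite{handbook} conjectured that any fixed number of them pack when $n$ is large. Balogh and Palmer \cite{BaPa} showed that the $\frac1{10}n^{1/4}$ largest trees pack into $K_{n+1}$, and into $K_n$ if none is a star. \.Zak \cite{Za} packed the five largest into $K_n$. The strongest result in this direction is due to Janzer and Montgomery \cite{JaMo}, who proved Bollob\'as's conjecture by packing the $cn$ largest trees into $K_n$ for a small absolute constant $c>0$.

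More is known when the degrees are restricted. B\"ottcher, Hladk\'y, Piguet and Taraz \cite{BHPT} proved an approximate form of TPC for trees of bounded degree, and Ferber and Samotij \cite{FeSa} extended it to maximum degree $cn/\log n$. For large $n$, the exact conjecture under these two restrictions was proved by Joos, Kim, K\"uhn and Osthus \cite{JKKO} and by Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz \cite{ABCHPT}, respectively. Janzer and Montgomery \cite{JaMo} proposed removing the degree bound from the approximate form, that is, packing the $(1-o(1))n$ \emph{smallest} trees. A preprint of Chalise, Clark and Gnang \cite{CCG} claims an algebraic proof of the whole conjecture. We have not verified it and do not use it, and later work such as \cite{Ci} still states TPC as a conjecture.

We identify a graph with its vertex set when convenient, and write $[k]=\{1,\dots,k\}$. Vertices of $K_n$ are called \emph{hosts}, to distinguish them from vertices of trees. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$, and ``whp'' for ``with probability $1-o(1)$''. Floors and ceilings are omitted where they do not matter. Our main result is the following.

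\begin{thm}\label{main}
Let $\eps>0$, let $n$ be sufficiently large and let $t=(1-\eps)n$. If $T_1,T_2,\dots,T_t$ are trees with $|T_i|=n-i+1$, then they pack into $K_n$.
\end{thm}

A tree is contained in a tree of any larger order, so we may omit any $\eps n$ of the trees in place of the smallest ones. This includes the problem proposed in \cite{JaMo}.

\begin{cor}\label{any}
Let $\eps>0$ and let $n$ be sufficiently large. Any $(1-\eps)n$ trees of distinct orders, each at most $n$, pack into $K_n$.
\end{cor}

Applying this in a slightly larger complete graph, we can pack the whole sequence.

\begin{cor}
Let $\eps>0$ and let $n$ be sufficiently large. Any trees $T_1,T_2,\dots,T_n$ with $|T_i|=n-i+1$ pack into $K_{(1+\eps)n}$.
\end{cor}

The number of trees in Theorem~\ref{main} is asymptotically best possible, but we do not prove Conjecture~\ref{tpc} itself. Note that the conjecture for large $n$ is equivalent to the conjecture for all $n$: if the first $n-k$ trees are stars, then any packing of them leaves exactly a $K_k$ for the rest.

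Several ideas in the proof have earlier sources. Placing the vertices of high degree first and the leaves last follows \cite{BaPa}. From \cite{JaMo} we take the ordered set of future star centres, at each of which a larger tree may use one edge on average, and the idea of trading the hosts that a tree omits for additional ends of that tree. Our fractional packing starts from a decomposition into stars and paths in the spirit of \cite{ZaLi}. The treatment of large codegrees when we round it is related to work of Kahn and Kayll \cite{KaKa}, and we use the switching argument of Sauer and Spencer \cite{SaSp}.

Section~\ref{prelim} collects the tools. One of them, Proposition~\ref{cover}, is proved in Section~\ref{proof1}. Theorem~\ref{main} is proved in Section~\ref{proof2}.

\section{Preliminaries}\label{prelim}

Ehard, Glock and Joos \cite{EGJ} proved the following.

\begin{thm}\label{egj}
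Let $\delta\in(0,1)$, $r\ge2$ and $\xi=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\xi^2})$ edges. Given at most $\exp(\Delta^{\xi^2})$ functions $\omega:E(\cH)\to\mathbb R_{\ge0}$, there is a matching $M$ such that $\omega(M)=(1\pm\Delta^{-\xi})\omega(E(\cH))/\Delta$ for each given $\omega$ with $\omega(E(\cH))\ge\Delta^{1+\delta}\max_e\omega(e)$.
\end{thm}

If the edges of a hypergraph carry weights, the \emph{load} of a vertex is the total weight of the edges containing it. The \emph{joint load} of two vertices is the total weight of the edges containing both.

\begin{cor}\label{nibble}
Fix $r$. Let $\cH$ have at most $n^r$ edges, possibly repeated, each of size between $2$ and $r$. Let $f$ be a non-negative weighting with loads at most $1$ and joint loads at most $n^{-1/20}$. Given at most $n^2$ functions $\omega:E(\cH)\to[0,r]$, there is a matching $M$ with $\omega(M)\ge(1-o(1))\sum_ef(e)\omega(e)-\sqrt n$ for each of them.
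\end{cor}

\begin{proof}
Pad every edge to size $r+1$ with new vertices. Put $\Delta=n^{1/20}$ and keep each edge $e$ independently with probability $\Delta f(e)$. Whp the degrees are at most $\Delta+\Delta^{2/3}$, the codegrees are at most $\log^2n$, and each $\omega$ with $\sum f(e)\omega(e)\ge\sqrt n$ has total $(1+o(1))\Delta\sum f(e)\omega(e)$. Apply Theorem~\ref{egj} with $\delta=1/2$.
\end{proof}

We use Chernoff bounds freely, including for sums whose terms have bounded conditional expectations. We also use McDiarmid's inequality \cite{McD} in the following form. Let $X$ be a linear combination of indicators with non-negative coefficients of sum at most $\tau$. Suppose that each indicator depends on at most $r$ members of a family of independent random variables, and that the coefficients of the indicators depending on any one variable sum to at most $\delta$. Then
\begin{equation}\label{mcd}
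\Pr(|X-\mathbb EX|>s)\le2\exp\bigl(-2s^2/(r\tau\delta)\bigr).
\end{equation}

The next two claims are standard ways of cutting a tree.

\begin{claim}\label{bunch}
Let $T$ be a rooted tree and $s\ge1$. The non-root vertices can be partitioned into sets $Q_1,\dots,Q_r$ of size at most $2s$, where $r\le|T|/s+1$, with the following property. For each $j$ there is a vertex $z_j$, which is the root or lies in an earlier set, such that every vertex of $Q_j$ has its parent in $Q_j\cup\{z_j\}$.
\end{claim}

\begin{proof}
Take a deepest vertex $z$ with at least $s$ proper descendants, and remove a minimal family of its branches with at least $s$ vertices in total. Repeat while possible, let the remaining non-root vertices form one more set, and reverse the order.
\end{proof}

\begin{claim}\label{sep}
Let $T$ be a rooted tree on at most $n$ vertices, $H\subset T$ and $s\ge2$. There is a set $S\supset H$ containing the root, with $|S|\le4|H|+8n/s+8$, such that every component of $T-S$ has at most $s$ vertices. Moreover, besides the edge from its root to the parent of that root, a component sends at most one edge to $S$, and this edge is not incident to its root.
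\end{claim}

\begin{proof}
Take $H$, the root, and the vertices $z_j$ given by Claim~\ref{bunch} for $s/2$. Close this set under taking deepest common ancestors. Now every component sends at most one further edge to the set. Whenever this edge is incident to the root of the component, add that root. Each of the last two operations at most doubles the size.
\end{proof}

A \emph{weighted set} is a finite set in which every element has two non-negative weights, not both zero, and all weights together sum to at most $2n$.

\begin{claim}\label{balance}
For every small $\eta>0$, weighted sets can be divided into types, whose number depends only on $\eta$, such that the following hold for each of the two weights.
\begin{enumerate}
\itemsep0em
\item[(1)] The totals of two sets of the same type differ by at most $\eta n$.
\item[(2)] Suppose we have $m$ boxes and at most $(1-\mu)m$ sets of one type. Their elements can be put into the boxes in any order, each time with a free choice among at least $\mu m$ boxes, so that no box exceeds the total of any one set by more than $\eta n$.
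\end{enumerate}
\end{claim}

\begin{proof}
Put $\kappa=\eta/10$ and call the sum of the two weights of an element its size. Each element of size at least $\kappa^2n$ forms a class by itself, and we number these classes arbitrarily. Divide the other elements into at most $1/\kappa+1$ classes according to the ratio of first weight to size, rounded down to a multiple of $\kappa$. The type records both totals of every class, rounded down to multiples of $\kappa^3n$. This gives (1).

A large element may go into any box that has no element of its class. A small element may go into any box whose total size from its class is at most the largest total size of that class in one set. At least $\mu m$ boxes qualify. The large classes cause an excess of at most $2\kappa n$, and the others an excess of at most $6\kappa n$.
\end{proof}

Our last tool covers an ordered set with part of a tree, so that children are higher than their parents.

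\begin{prop}\label{cover}
Let $1/n\ll\delta\ll\eps$. Let $G$ be a graph with at most $\delta n^2$ edges on a linearly ordered set $V$, properly coloured with $d+1\le\delta n$ colours. Let $T$ be a rooted tree on at most $n$ vertices, and let $P$ be a subtree containing the root with $|T-P|\ge|V|+\eps n/2$. Then there are $Q\subset T-P$ and an injection $f:Q\to V$ with $|V-f(Q)|\le d$ such that:
\begin{enumerate}
\itemsep0em
\item[(1)] If $y\in Q$ has parent $x\in Q$, then $f(y)>f(x)$ and $f(x)f(y)\notin G$.
\item[(2)] Every $y\in Q$ has at most one child outside $Q$. Those that have one can be given distinct points $f^*(y)\in V-f(Q)$ with $f^*(y)>f(y)$ and $f(y)f^*(y)\notin G$.
\end{enumerate}
\end{prop}

\section{Proof of Proposition~\ref{cover}}\label{proof1}

\begin{proof}
Choose $\delta\ll\theta\ll\kappa\ll\eps$. We maintain a rooted forest $F$, initially $T-P$, which may acquire \emph{dummy} leaves. A \emph{class} is the uncovered part of a colour class, provided it is non-empty. We use three operations.
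\begin{itemize}
\itemsep0em
\item To \emph{discard} vertices is to delete a set that is closed under taking parents in $F$.
\item To \emph{release} a non-dummy vertex $z$, delete it. Suppose that $z$ had a parent $x$ in $F$. If $x$ has no dummy child, give it one. Otherwise delete that dummy and release $x$ as part of the same operation.
\item To \emph{embed} some components of $F$, map them injectively to uncovered points so that every child is higher than its parent and not adjacent to it in $G$. Then delete them from $F$.
\end{itemize}
Any union of components can be embedded onto any equally large subset of one class.

We will cover $V$ using at most $d$ release operations. This suffices. Each release creates at most one dummy, so we can let $Q$ be the set of embedded non-dummy vertices. If $y\in Q$ has a child outside $Q$, then that child was released, it is the only such child, and $y$ was embedded together with a dummy child. Let $f^*(y)$ be the image of this dummy.

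The releases remove at most $3d$ vertices, and before the last round we will discard at most $\eps n/3$. Hence $|F|$ is always at least the number of uncovered points.

\medskip

{\bf A round:}
Let $C$ be a smallest class, $m=|C|$, and let $V'$ be the union of the other classes. If $V'$ is empty, discard all but $m$ vertices, embed these onto $C$ and stop. Otherwise, if some vertex has at least $m$ proper descendants in $F$, release a deepest such vertex. Now the components with at most $m$ vertices have at least $m$ vertices in total. Take a minimal family of them with this property, and let $A$ be one of its members. Write $a=|A|$, and let $m-r$ be the total size of the others. Then $1\le r\le a\le m$.

We discard $a-r$ vertices of $A$ and embed the rest of the family onto $C$ if one of the following holds:
$$a-r\le10\kappa m,\qquad m\le1/\theta,\qquad|V'|\le\kappa n,\qquad e_G(C,V')>\theta m|V'|.$$
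Summed over all rounds, these four cases discard at most $10\kappa n$, $\delta n/\theta$, $2\kappa n$ and $\delta n/(\theta\kappa)$ vertices, respectively. The third bound uses $m\le|V'|$. For the fourth we may assume $|V'|>\kappa n$, and no edge of $G$ is counted in two rounds.

\medskip

{\bf Splitting $A$ between two classes:}
Suppose that none of the four conditions holds. By averaging, some other class has a subset $C'$ with $|C'|=m$ and $e_G(C,C')\le\theta m^2$. Put $r'=r+10\kappa m<a$. Regard the order as cyclic. Averaging over its $m$ starting points in $C$ gives a cyclic interval $J$ with $|C\cap J|=r'$ and $|C'\cap J|\le r'$. Let $L$ consist of $C\cap J$ and $a-r'$ points of $C'-J$. Then $|L|=a$, and in the linear order $L$ consists of at most three runs, each inside one class. Call a point of $L$ \emph{busy} if it has more than $\sqrt\theta m$ neighbours in $L$. At most $2\sqrt\theta m$ points are busy.

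Apply Claim~\ref{bunch} to $A$ with $s=\kappa m$. Discard the root and the first few sets $Q_j$, between $8\kappa m$ and $10\kappa m$ vertices in all. Place the remaining sets in order, moving upwards through $L$ and placing parents before children. Skip busy points and neighbours of the images of the vertices $z_j$ placed so far. Each $Q_j$ goes into a single run, and we move to the next run if the current one has too few usable points. The number of points skipped is at most
$$2\sqrt\theta m+(1/\kappa+1)\sqrt\theta m+6\kappa m<8\kappa m,$$
so the process succeeds and embeds what is left of $A$.

At most $10\kappa m$ points of $L$ stay uncovered, so between $r$ and $r'$ points of $C$ have been covered. Discard at most $10\kappa m$ vertices from the other members of the family and embed the rest onto what remains of $C$. Rounds of this kind discard at most $20\kappa n$ vertices in total.

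Every round finishes a class and the last round has no release, so there are at most $d$ releases.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof2}

Most trees that consist mainly of leaves on a few vertices will be assigned a host in an ordered set $W$, and will be packed last. Each of the other trees may use, on balance, one downward edge at each host of $W$ assigned to a smaller tree. A few of these other trees are packed directly, because they have almost no hosts to omit. For the rest we construct a fractional packing and round it.

\begin{proof}
We may assume that $\eps$ is small. Choose
$$1/n\ll\mu\ll\eta_0\ll\gamma_0\ll\eta_1\ll\gamma_1\ll\eta_2\ll\gamma_2\ll q\ll\alpha\ll\eps,$$
and put $m=n^{0.2}$. Constants in $O(\cdot)$ depend only on $\eps$ and $\alpha$.

\medskip

{\bf Partition of the set of trees:}
Root each $T_i$ and apply Claim~\ref{sep} with $H=\emptyset$ and $s=n^{0.9}$. This gives a set $H_i$ of at most $9n^{0.1}$ vertices, which we call \emph{hubs}. Any other vertex has degree at most $n^{0.9}+2$ and at most one child that is a hub. A \emph{hub edge} joins two hubs, and a \emph{hub leaf} is a leaf outside $H_i$ that is adjacent to a hub.
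\begin{enumerate}
\itemsep0em
\item[(1)] $T_i$ is \emph{star-like} if some vertex, its \emph{centre}, is adjacent to at least $|T_i|-2\alpha n$ leaves.
\item[(2)] $T_i$ is \emph{heavy} if it is not star-like and has at least $|T_i|-\alpha n$ hub leaves.
\item[(3)] $T_i$ is \emph{light} otherwise.
\end{enumerate}

The first $\gamma_0n$ heavy trees, or all of them if there are fewer, are \emph{early}. In any other heavy tree, call a hub $y$ \emph{rich} if at least $(1-\sqrt\alpha)\deg y$ of its neighbours are hub leaves, and \emph{poor} otherwise. The poor hubs of a tree have total degree at most $2\sqrt\alpha n$. Group these trees by $\lfloor i/(\eta_0n)\rfloor$ and by the type of their set of rich hubs, using Claim~\ref{balance} with accuracy $\eta_0$ and weights $\deg y$ and $0$. In each group choose $\mu n$ trees, or all if there are fewer, and call them \emph{extra}. There are at most $\gamma_0^4n$ extra trees. The remaining heavy trees are \emph{final}.

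For $j=1,2$, let $i_j$ be the least index such that at least $\gamma_jn$ light trees precede $T_{i_j}$ and at least $\eta_j^2n$ light trees have index in $[i_j,i_j+\eta_jn)$. Put $i_j=t+1$ if there is none. At most $(\gamma_j+2\eta_j)n$ light trees have index below $i_j$. Let $\cF_0,\cF_1,\cF_2$ consist of the light trees with indices in $[1,i_1)$, $[i_1,i_2)$ and $[i_2,t]$, respectively.

\medskip

{\bf Partition of $K_n$:}
Let $I$ be the set of indices of the star-like, extra and final trees. Choose distinct hosts $w_i$ for $i\in I$. They form the set $W$. Let $B$ be the set of all other hosts and $N=|B|$. We regard $w_i$ as higher than $w_j$ if $i<j$, and all of $W$ as higher than $B$. An edge meeting $W$ is \emph{charged} to its higher end. Put $W_i=\{w_j:j\ge i\}$ and $\rho_i=|[i-1]-I|$. Then
\begin{equation}\label{room}
|B\cup W_i|=|T_i|+\rho_i,\qquad N=\eps n+|[t]-I|\ge\eps n+\rho_i.
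\end{equation}
Each early, extra or light tree $T_i$ will be embedded in $B\cup W_i$. If there are more than $\gamma_0n$ heavy trees, let $W^*$ be the set of hosts $w_j$ such that $T_j$ comes after all early trees. Otherwise let $W^*=\emptyset$.

In $B$ choose disjoint sets $B_0,X_1,X_2$ of size $\eps n/10$ each, $Y$ of size $qn$ and $Z$ of size $4\gamma_2n$. Let $B_1$ be the rest of $B$. Its size exceeds the number of light trees by at least $\eps n/2$.

\medskip

{\bf Packing of the early and extra trees:}
We pack these trees in order, putting every vertex other than a hub leaf into $B_0$. Let $\zeta=\sqrt{\gamma_0}$ and call a host \emph{busy} if it meets at least $\zeta n$ used edges. There are never more than $4\zeta n$ busy hosts. Let $x_v$ be the proportion of $B_0$ joined to the host $v$ by used edges. We ensure that after $k$ trees
\begin{equation}\label{squares}
\sum_vx_v^2\le(1-2\alpha)k.
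\end{equation}

Let $T_i$ be the next tree. As it is heavy, its hubs can be split into two parts, each having at least $\alpha n$ hub leaves. Place the hubs with parents before children. Each goes to a uniformly random host of $B_0$ that is not busy, is not yet used by $T_i$, and, if the parent is a hub, is joined to the host of the parent by an unused edge.

Call a host $v$ \emph{bad} if, in each of the two parts, at least a $1-\alpha^2$ proportion of the hub leaves have their parent on a host joined to $v$ by a used edge. The expected product of these two proportions is at most $(1+O(\zeta))x_v^2$. By Markov's inequality and (\ref{squares}), we can place the hubs so that at most $(1-\alpha)k$ hosts are bad. Then place the other vertices that are not hub leaves greedily on non-busy hosts of $B_0$. Each has at most two neighbours placed before it.

The hub leaves will avoid the bad hosts. If $T_i$ is early, they will also avoid the next $\min(\lfloor\alpha k\rfloor,|W^*|)$ hosts in a fixed cyclic order of $W^*$, continuing from where the previous tree stopped. Enough hosts remain by (\ref{room}), since $\rho_i\ge k$ for an early tree and $\rho_i\ge\gamma_0n\ge(1-\alpha)k$ for an extra tree.

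First put $\alpha n/3$ hub leaves from each part greedily into $B_0$, taking at most half of the leaves of any hub. Then choose as many permitted hosts as there are leaves left. Each leaf is unable to use at most $\zeta n$ of them. Each of them, not being bad, can take at least $\alpha^3n/2>\zeta n$ of the leaves. Hall's theorem completes the embedding.

Let $\delta_v$ be the number of edges of $T_i$ from $v$ to $B_0$. On hosts of hubs, $\delta_v\le|B_0|-\alpha n/3$, and these values sum to at most $|B_0|+o(n)$. Elsewhere $\delta_v=o(n)$. Hence $\sum\delta_v^2\le(1-3\alpha)|B_0|^2$. Only hub leaves were put on busy hosts, so $\sum x_v\delta_v=O(\zeta n)$. Thus the left side of (\ref{squares}) grows by at most $1-3\alpha+O(\zeta)\le1-2\alpha$, as required.

Let $Y_0\subset B_0$ be the final set of busy hosts. Each of them still has at least $\alpha n/4$ unused edges to $B_0$. Every used edge meets $B_0$, and each tree charges at most one edge to any host of $W$. Finally,
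\begin{equation}\label{gain}
\text{every host of $W^*$ is omitted by at least $2\gamma_0^3n$ early trees.}
\end{equation}

\medskip

{\bf Partition of the trees in $\cF_0$:}
Let $T\in\cF_0$ have $L$ leaves. Apply Claim~\ref{bunch} with $s=\eps n/20$ and call the $O(1)$ vertices $z_j$ \emph{joints}. Some $Q_j$ contains at least $\eps L/50$ leaves of $T$, which we call \emph{spare leaves}. Put $P'=Q_j\cup\{z_j\}$ and root $T$ at $z_j$ from now on, keeping the same hubs. Only the joints in $P'$ can have neighbours outside $P'$.

Call a vertex \emph{plain} if it has degree at most $20/\alpha$ and neither it nor any neighbour is a hub. We extend $P'$ to a subtree containing $\alpha n/5$ plain vertices. If $T$ has at most $\alpha n/2$ non-leaves, add all of them and $\alpha n/5$ plain leaves, which exist as $T$ is light. Otherwise add a subtree of $\alpha n/2$ non-leaves that meets $P'$, and one child of each of its vertices. All but $\alpha n/10+o(n)$ of these children are plain. In either case choose an independent set $A$ of $\alpha^4n$ of these plain vertices and add all their neighbours. The resulting subtree $P$ has at most $\eps n/5$ vertices.

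\medskip

{\bf Covering $W$ with the trees in $\cF_0$:}
We build a graph $G$ on $W$, initially empty. Let $T_i$ be the $(d+1)$st tree of $\cF_0$, so $d\le\rho_i$. We apply Proposition~\ref{cover} to $T_i$, its subtree $P$ and $G[W_i-U_i]$, where $U_i$ is a small set specified below. The size condition follows from (\ref{room}). We then add to $G$ the pairs $f(x)f(y)$ and $f(y)f^*(y)$ from the proposition. Pairs of the second kind are called \emph{loans}. They are not edges of $T_i$, and are kept for later use at $f(y)$. Each tree gives a host at most one new lower neighbour in $G$. So for $d<n^{0.9}$ we take $U_i=\emptyset$ and colour greedily from the bottom with $d+1$ colours.

After $n^{0.9}$ trees, or at the end if $\cF_0$ is smaller, we pause to place the hubs of the final trees. For each group containing a final tree, take the hosts $w_i$ of all its trees and ignore the $o(n)$ hosts of degree more than $n^{0.95}$ in $G$. Split the rest at random into \emph{cells} of $m$ hosts, ignoring a remainder. Whp $G$ has maximum degree $o(m)$ inside every cell. Distribute the final trees of the group evenly among its cells. Because of the extra trees, a cell receives at most $(1-\mu/2)m$ trees.

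Here and below, hubs are placed with parents before children according to the following rule.
\begin{quote}
$(*)$ The host of a hub is not yet used by the same tree. It is not joined to the host of the parent, if the parent is a hub, by an edge of $G$ or an earlier hub edge. The hubs already on it have in total fewer than $n^{0.15}$ neighbours that are hubs.
\end{quote}
This excludes $o(m)$ hosts of a cell and $o(n)$ hosts of $X_2$, and it keeps the maximum degree of the graph of hub edges below $2n^{0.15}$. Put the rich hubs into the cell of their tree using Claim~\ref{balance}. Put each poor hub on a host of $X_2$ whose poor hubs so far have total degree less than $\alpha^{1/4}n$. No hub edge meets $B_0$, so none was used before. Add the hub edges inside $W$ to $G$. They all lie inside $W^*$.

For $d\ge n^{0.9}$, colour $W_i\cap W^*$ greedily with $d+1+m$ colours. Let $U_i$ be the union of $m$ colour classes, possibly empty, that have size at most $2n^{0.1}$ and contain no host lying in $\sqrt n$ earlier sets $U_k$. They exist because at least half of the classes are this small and there are at most $2n^{0.8}$ such hosts. Extend the other $d+1$ colours greedily to the rest of $W_i$ and apply the proposition. Note that $|U_i|\le2n^{0.3}$. We complete the trees of $\cF_0$ later.

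\medskip

{\bf Partition of the trees in $\cF_1$ and $\cF_2$:}
When dealing with $\cF_j$ we write $\eta=\eta_j$. Cut its range of indices into consecutive \emph{blocks} of length $\eta n$, the last possibly shorter. Number the blocks of both families together as $b=1,2,\dots$.

For $T_i\in\cF_j$, Claim~\ref{sep} with $s=\eta^{-4}$ gives a set $S_i\supset H_i$ of size $O(\eta^4n)$. The components of $T_i-S_i$ are called \emph{pieces}, and their edges to $S_i$ are \emph{attachments}. The \emph{parent} of a piece is the parent of its root. For $y\in S_i$ let $a(y)$ be the number of pieces with parent $y$. Put
$$\theta_i=\sum_{y\in H_i}\frac{a(y)}{|T_i|},\qquad\theta_i'=\sum_{y\in S_i-H_i}\frac{a(y)}{|T_i|},\qquad\varphi_i=1-\theta_i-\theta_i'.$$
The pieces contain at most $\varphi_i|T_i|$ edges. A piece whose parent is a hub is either a hub leaf or has at least two vertices, none a hub leaf. As $T_i$ is light, $\theta_i\le1-\alpha/2$.

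Group the light trees of a block by the type of $H_i$, with accuracy $\eta^4$ and weights $a(y)$ and $\deg y-a(y)$. Split each group into sets of $(1-\eta)m$ trees, one set possibly smaller, and give each set its own cell of $m$ hosts in $B_1$. Place the hubs there using $(*)$ and Claim~\ref{balance}. The second weights on any one host sum to $O(\eta^4n)$.

For a cell let $\Lambda=\max_i\theta_i|T_i|+\eta n$, where $i$ runs over its trees, and put $\beta_y=(a(y)+n^{0.7})/\Lambda$ for each of its hubs. These numbers sum to at most $1$ over each tree and over each host. By the Birkhoff--von Neumann theorem there is a random set of hubs that contains each $y$ with probability $\beta_y$, has at most one hub from each tree, and has at most one hub on each host. We call it a \emph{selection}.

For $u$ in the cell put $\theta(u)=\Lambda/\min_i|T_i|$. Then $\theta(u)\ge\eta$, and $\theta_i\le\theta(u)\le\theta_i+O(\eta)$ for each tree of the cell. Put $\theta=1/2$ on $Z$ and $\theta=0$ on all remaining hosts. Let $\nu=1-\theta$, so $\nu\ge\alpha/3$ everywhere.

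\medskip

{\bf A fractional packing:}
We first pack stars and linear forests on an auxiliary set $[N]\cup W$. For a block $b$ put
$$h_b=\Bigl\lceil\sum_u\theta(u)\Bigr\rceil,\qquad s_b=\Bigl\lceil\sum_i\theta_i'\Bigr\rceil,\qquad p_b=\Bigl\lceil\eta^2n+\sum_i\varphi_i\Bigr\rceil,$$
where $u$ runs over the hosts in its cells and $i$ over its light trees. Let $c_0=0$, $d_0=|\cF_0|+m$, $c_b=c_{b-1}+h_b+s_b$ and $d_b=d_{b-1}+p_b$. Then $c_b+d_b$ is at least the number of light trees up to the end of block $b$, and exceeds it by $O(\eta n)$. Let $V_b$ consist of the integers in $(c_b+d_b,N]$ and the hosts $w_k$ with $k$ beyond block $b$. By (\ref{room}), $|V_b|\ge|T_i|-O(\eta n)$ for each light tree of the block.

For each integer $d\in(d_{b-1},d_b]$ in turn we define an injection $g_d$ on $V_b$. On integers put $g_d(x)=x-d$. Then go through $V_b\cap W$ from the bottom, keeping a list of $d$ points, initially $N-d+1,\dots,N$. At $w$, let $g_d(w)$ be a point of the list that is neither a neighbour of $w$ in $G$ nor an earlier value $g_{d'}(w)$, and replace it in the list by $w$. This is possible since at most $d_0+(d-d_0-1)<d$ points are excluded.

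The \emph{star pairs} of block $b$ are the pairs between $(c_{b-1},c_b]$ and $V_b$. Its \emph{path pairs} are the pairs $xg_d(x)$ with $x\in V_b$ and $d\in(d_{b-1},d_b]$. All these pairs, over all blocks, are distinct. For pairs meeting $W$ this holds by construction. Inside $[N]$, a star pair of block $b$ has smaller end at most $c_b$ and difference greater than $d_b$. A path pair of block $b'$ has smaller end greater than $c_{b'}$ and difference at most $d_{b'}$. Equality would force both $b'<b$ and $b<b'$.

Now we transfer this packing to $K_n$. To each point $x$ assign a probability distribution $\kappa(x,\cdot)$ on the hosts:
\begin{itemize}
\itemsep0em
\item for the first $h_b$ points of $(c_{b-1},c_b]$ it is proportional to $\theta$ on the cells of block $b$;
\item for the last $2\gamma_2n$ points of $[N]$ it is uniform on $Z$;
\item for the other points of $[N]$, which we call \emph{floating}, it is proportional to $\nu$ on $B$;
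\item for $w\in W$ it is concentrated on $w$.
\end{itemize}
The number of floating points is $\sum_{v\in B}\nu(v)-o(n)$, so $\sum_x\kappa(x,v)=1+o(1)$ for every host $v$. Define
$$\pi_b(u,v)=\frac1{p_b}\sum_{d_{b-1}<d\le d_b}\ \sum_{x\in V_b}\kappa(x,u)\,\kappa(g_d(x),v),\qquad\sigma_b(v)=q\sum_{x\in[c_b+d_b]}\kappa(x,v).$$
The matrix $\pi_b$ has total $|V_b|$ and entries at most $2/(\eta^2n)$. Its row sums $R_b$ and column sums $C_b$ satisfy
\begin{equation}\label{margins}
R_b(v)\le1-\sigma_b(v)/q+o(1),\qquad C_b(v)\le1+o(1).
\end{equation}
Also $\sum_{v\in B}\sigma_b(v)\ge q\gamma_jn$ for a block of $\cF_j$.

Let $r_b=(1-q)R_b+qC_b$, and let $\psi$ be the probability distribution proportional to $\nu$ on $B-Y-Y_0$. Put
$$\lambda_j(u,v)=\sum_{b\text{ a block of }\cF_j}\bigl(p_b\pi_b(u,v)+s_b\psi(u)r_b(v)\bigr).$$
Put $\lambda^*(u,v)=\theta(u)r_b(v)$ if $u$ is in a cell of block $b$, and $\lambda^*(u,v)=0$ otherwise. Let $\lambda=\lambda_1+\lambda_2+\lambda^*$.

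\begin{claim}\label{slack}
If $u$ and $v$ are not both in $W$, then $\lambda(u,v)+\lambda(v,u)\le1-\eps^2\nu(u)\nu(v)/5$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
Replace $r_b$ by $R_b$, and $\psi$ by the distribution of a floating point. This decreases the left side by at most $O(q)$. The result is at most the sum of $\kappa(x,u)\kappa(y,v)$ over the ordered pairs $(x,y)$ that form a star pair or a path pair. The same sum over all ordered pairs is $1+o(1)$.

Let $c$ and $d$ be the last values of $c_b$ and $d_b$. All points of $(c,N-2\gamma_2n]$ are floating, and $N-2\gamma_2n-c-d\ge2\eps n/3$. Two of these points with difference greater than $d$ form neither kind of pair. So at least $\eps^2n^2/4$ ordered pairs are missing from the sum, and for $u,v\in B$ each would contribute at least $\nu(u)\nu(v)/n^2$. If $u\in W$, then $u$ forms no pair with the points of $(c,N-2\gamma_2n-d]$, and these would contribute at least $\eps\nu(v)/2$. The claim follows as $q\ll\alpha$.
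\end{proof}

Give each pair $uv$ that is not inside $W$ at most one \emph{label}, independently of the other pairs, as follows.
\begin{center}
\begin{tabular}{lll}
label & probability & available when\\ \hline
$j$ & $\lambda_j(u,v)+\lambda_j(v,u)+\gamma_2$ & always\\
$u\to v$ & $\lambda^*(u,v)+\eta_j$ & $u$ is in a cell of $\cF_j$\\
reserve $j$ & $\gamma_2$ & $u,v\in B$\\
core & $\eps^2/10$ & $u,v\in X_1\cup X_2\cup W$
\end{tabular}
\end{center}
Here $j=1,2$, and the second row also applies with $u$ and $v$ exchanged. Claim~\ref{slack} shows that the probabilities sum to at most $1$, since $\nu=1$ on $X_1\cup X_2\cup W$. We say that the labels in the first three rows \emph{belong to} $\cF_j$.

\medskip

{\bf Rounding the fractional packing:}
Call the edges of the early and extra trees, and all hub edges placed so far, \emph{old}.

\begin{claim}\label{round}
Let $j\in\{1,2\}$. Let $D$ be a graph, which may depend on the labels, that consists of the old edges meeting $B$ and of further edges meeting $B$ that are not labelled reserve $j$. Suppose that all degrees in $D$ are $O(\sqrt{\gamma_{j-1}}\,n)$, except at $O(\sqrt{\gamma_{j-1}}\,n)$ hosts of $Y\cup Y_0$. Then whp the placement of the hubs extends to a packing of $\cF_j$ such that:
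\begin{enumerate}
\itemsep0em
\item[(1)] Every new edge avoids $D$. It has a label belonging to $\cF_j$, or it is a path pair inside $W$ from a block of $\cF_j$.
\item[(2)] The number of edges charged to $w_k$ is at most the number of $T_i\in\cF_j$ with $i<k$.
\item[(3)] If $j=1$, then no edge joins $W$ to $Y$.
\end{enumerate}
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
All new random choices are made independently of the labels and of $D$. Constants in $O_\eta(\cdot)$ may depend on $\eta=\eta_j$ and on the larger constants.

\emph{Step 1: the sets $S_i$.} Place the vertices of $S_i-H_i$ with parents before children. Each has at most two neighbours placed before it. Sample a host according to $\psi$. Reject it at once if $T_i$ already uses it, or if a pair joining it to the host of a placed neighbour is old or has been exposed. Otherwise expose the labels of these pairs, and accept the host if all of them are reserve $j$. Repeat until a host is accepted.

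Every host that is not rejected at once has the same chance, at least $\gamma_2^2$, of acceptance. So, as long as the exposed graph has maximum degree at most $\eta^3n$, the accepted host equals $u$ with conditional probability at most $(1+O(\eta^3))\psi(u)$. The vertices being placed have degree at most $n^{0.9}+2$. Chernoff bounds therefore give the following whp for every host $u$.
\begin{itemize}
\itemsep0em
\item For each block $b$, the sum of $a(y)/|T_i|$ over its vertices $y\in S_i-H_i$ on $u$ is at most $s_b\psi(u)+\eta^2$.
\item There are $O(\eta^4n)$ vertices of the sets $S_i$ on $u$, and they have $O(\eta^4n)$ neighbours in these sets in total.
\item The exposed degree of $u$ is $O(\eta^4n/\gamma_2^2)$, and so stays below $\eta^3n$.
\end{itemize}
In particular, $O(n)$ attachments end at any host. We condition on this step. The labels of the unexposed pairs are still independent and have their original distributions.

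\emph{Step 2: placements of the pieces.} Let $T_i$ be in block $b$. In $\pi_b$, set to zero the diagonal, the exposed pairs, and the rows and columns of the hosts of $S_i$. Then repeatedly set to zero any row or column of sum less than $\eta$. The resulting matrix $\pi$ has total $|V_b|-O(\eta n)$.

Map a piece of $T_i$ at random as follows. With probability $1-q$ the root is sent to a row of $\pi$, and otherwise to a column, chosen in proportion to its sum. A child of a vertex at row $u$ goes to column $v$ with probability proportional to $\pi(u,v)$. A child of a vertex at column $v$ goes to row $u$ with probability proportional to $\pi(u,v)$. Every edge of the piece then has distribution proportional to $\pi$. The \emph{weight} of a map is its probability multiplied by $\sum_{u,v}\pi(u,v)/\max(|V_b|,|T_i|)$.

Keep only the injective maps whose attachments fall on unexposed pairs, and call them \emph{placements}. The placements of a piece have total weight between $1-O(\eta)$ and $1$. Those in which $\ell$ given vertices have prescribed hosts have total weight $O_\eta(n^{-\ell})$.

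Give $w_k$ one \emph{token} for each $T_i\in\cF_j$ with $i<k$. By the choice of $i_j$, any $w_k$ used by a placement has at least $\eta^2n$ tokens. Form a hypergraph whose vertices, called \emph{resources}, are the pieces, the \emph{slots} $(i,v)$ where $T_i\in\cF_j$ and $v$ is a host, the pairs of hosts, and the tokens. A placement uses its piece, its slots, the pairs of its edges and attachments, and one token of $w$ for each edge charged to $w$. Its weight is shared equally among the possible choices of distinct tokens. If the parent of the piece is a hub on $u$ and the root goes to $v$, we call the uses of $(i,v)$ and $uv$ \emph{root uses}. All other uses are \emph{ordinary}.

The loads from ordinary uses are bounded as follows.
\begin{center}
\begin{tabular}{ll}
a piece, or a pair inside $W$ & $1$\\
a token & $1+O(\eta)$\\
a pair $uv$ not inside $W$ & $\lambda_j(u,v)+\lambda_j(v,u)+O(\eta)$\\
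a slot $(i,v)$ & $(1-\theta_i)(1-\sigma_b(v))+o(1)$
\end{tabular}
\end{center}
For slots, (\ref{margins}) shows that each vertex is sent to $v$ with weight at most $(1-\sigma_b(v)+o(1))/|T_i|$. For pairs we use Step 1, which also shows that attachments not at roots contribute $O(\eta)$. For tokens, an edge inside a piece is charged to $w$ only when $w$ is its row, because $g_d(w)$ is lower than $w$. Hence $T_i$ charges to $w$ a weight of at most $\varphi_i+\theta_i+\theta_i'+O(\eta)$.

Consider now the joint loads. If one of two resources is a token, their joint load is $O_\eta(1/n)$. With one exception, prescribing two other resources does one of three things: it fixes the piece and one host; it leaves $O(n)$ pieces and fixes two hosts; or it leaves $O(n^2)$ pieces and fixes at least three hosts. Each gives $O_\eta(1/n)$. The exception is a slot $(i,v)$ and a pair $uv$ that joins the root to the parent of the piece. If this parent is not a hub, the weight is $O_\eta(n^{-0.1})$. Thus only the two root uses of a placement can have large joint load. The next two steps merge them into one resource.

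\emph{Step 3: selections.} For each cell of $\cF_j$ and each host $v$ take an independent selection. Consider a placement of a piece whose parent is a hub $y$, with root on $v$. Keep it only if $y$ lies in the selection for $v$, and in that case divide its weight by $\beta_y$. This preserves expectations and multiplies weights by $O(n^{0.3})$. If the hub of $T_i$ selected for $v$ lies on $u$, then the load of $(i,v)$ from root uses is now at most $\lambda^*(u,v)$.

Fix a resource, a cell and a host $v$. The placements that make ordinary use of the resource and depend on this selection had total weight $O_\eta(m/n)$, since each of the at most $m$ trees contributes $O_\eta(1/n)$. We may therefore apply (\ref{mcd}) with $\tau=O(n^{0.3})$ and $\delta=O_\eta(n^{-0.5})$. Whp all ordinary loads change by $o(1)$. Apart from the two root uses of a placement, joint loads remain $O_\eta(n^{-0.1})$.

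No vertex of $S_i$ lies in $Y\cup Y_0$. So before this step the placements of a given piece that use an edge of $D$ had weight $O_\eta(\sqrt{\gamma_{j-1}})$. The selections are independent of $D$, so whp this remains true, again by (\ref{mcd}).

\emph{Step 4: labels.} Call $(i,v)$ a \emph{root slot} if the selection for $v$ contains a hub of $T_i$, on $u$ say, and $uv$ is unexposed and labelled $u\to v$. Using independent coins, declare any other slot \emph{reserved} with probability $\sigma_b(v)$ and \emph{ordinary} otherwise. Given the selections, $(i,v)$ is ordinary with probability at least $(1-\theta_i-O(\eta))(1-\sigma_b(v))$.

A placement \emph{survives} if each of its slots is a root slot or an ordinary slot according to its use, and each pair of which it makes ordinary use is inside $W$ or labelled $j$. Keep the survivors and divide their weights by their probabilities of survival. This multiplies weights by $O_\eta(1)$. A pair labelled $u\to v$ belongs to at most one root slot, so we may delete from each placement the pair of which it makes root use. All joint loads are now $O_\eta(n^{-0.1})$.

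Fix a resource, and condition on the label and coin, if any, that determine its status. Any other label or coin affects placements through this resource of weight $O_\eta(n^{-0.1})$. The same bound holds for the placements through it that use a second resource governed by the conditioned label. By (\ref{mcd}), whp its new load is at most $o(1)$ plus its previous load of the relevant kind divided by the probability of its status. By the table and the choice of the label probabilities, this is at most $1+O(\eta)$. Likewise the load of each piece changes by $o(1)$.

Delete the placements that use an edge of $D$. As $\gamma_{j-1}\ll\eta$, each piece loses weight at most $\eta$. Scale by $1-O(\eta)$ and apply Corollary~\ref{nibble}. Use one function $\omega$ for each tree, counting its vertices, and one for each host $u$, counting attachments to vertices of the sets $S_i$ on $u$. We obtain compatible placements that leave $O(\eta n)$ vertices of each tree and $O(\eta n)$ attachments at each host unembedded.

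\emph{Step 5: the remaining pieces.} Whp, for each $i$ and any two hosts of $B$, there are at least $\eta^{1/3}n$ hosts $v\in B$ such that $(i,v)$ is reserved and both pairs to $v$ are labelled reserve $j$. Indeed, the expected number is at least $\alpha\gamma_2^2q\gamma_jn/10$.

Embed the remaining pieces greedily on such slots and pairs, with parents before children. Each vertex has at most two placed neighbours. Avoid $D$, the exceptional hosts of $D$, the hosts already used by the tree, and the $O(\sqrt\eta\,n)$ hosts that already meet $\sqrt\eta\,n$ used pairs labelled reserve $j$. No host ever meets more than $O(\sqrt\eta\,n)$ such used pairs, so a choice always exists.

Property (1) holds by construction, and the tokens give (2). For $j=1$ we have $d_b\le2\gamma_2n$, so an edge inside a piece that joins $W$ to $B$ ends in $Z$. The sets $S_i$ avoid $Y$, and (3) follows.
\end{proof}

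\medskip

{\bf Packing of the light trees:}
First pack $\cF_1$ by Claim~\ref{round}, with $D$ the graph of old edges meeting $B$. Next we complete the trees of $\cF_0$ one at a time.

Before each tree, let $F$ consist of all used edges meeting $B$ and all pairs labelled reserve $2$. Let $E$ be the union of $Y$, $Y_0$ and the cells of $\cF_1$, so $|E|\le2qn$. A host of $Y$ is \emph{fresh} until it receives a special vertex, as defined below. We maintain two properties.
\begin{enumerate}
\itemsep0em
\item[(i)] Every host that is fresh or outside $E$ has $O(\gamma_2n)$ $F$-neighbours in $B$. A fresh host has no $F$-neighbour in $W$.
\item[(ii)] Every host is non-adjacent in $F$ to at least $\alpha^2n$ hosts of $B$.
\end{enumerate}
Whp they hold initially. Indeed, the cells of $\cF_1$ contain $O(\gamma_2n)$ hosts, and $\sum(p_b+s_b)=O(\gamma_2n)$ over its blocks. So the labels belonging to $\cF_1$ give each host $O(\gamma_2n)$ neighbours in $B$, with at most $\theta(u)N$ more for a host $u$ in a cell of $\cF_1$. The rest follows from the properties of $Y_0$ and Claim~\ref{round}(3).

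Let $T=T_i\in\cF_0$, with $P'$, $P$ and $A$ as above. Part of $T-P$ is already placed in $W$. Let $\ell(y)$ be the number of spare leaves adjacent to $y$, and choose $y^*$ maximizing $\ell$. The \emph{special} vertices are $y^*$, the joints, and the vertices of degree at least $\sqrt{\gamma_1}n$. A vertex is \emph{fat} if its degree exceeds $\alpha^{-3}$. The fat vertices have total degree at most $2L$.

We first process the vertices that are special, fat or adjacent to $A$. There are at most $23\alpha^3n$ of them. Those that are joints or lie outside $P'$ come first, and the others second. In each of these two passes parents come before children. A vertex currently in $W$ is skipped. Any other vertex has $O(1)$ neighbours already placed in $B$.

A special vertex goes to a fresh host that has no $F$-edge to the hosts of its placed neighbours. A non-special vertex $y$ goes to a uniformly random host of $B-E$ subject to the following conditions.
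\begin{itemize}
\itemsep0em
\item The host is not yet used by $T$ and meets fewer than $\sqrt{\gamma_1}n$ edges of earlier trees of $\cF_0$.
\item It has no $F$-edge to the host of a placed neighbour of $y$, except that if $y$ is fat, it may have $F$-edges to the hosts of at most a $\sqrt{\gamma_2}$ proportion of the children of $y$ in $W$.
\item In the second pass, it has $F$-edges to at most half of the current holes, defined next.
\end{itemize}
When a fat vertex is placed, we remove from $W$ those of its children whose hosts are $F$-neighbours of its host. The vacated hosts are \emph{holes}. At most $2\sqrt{\gamma_2}L$ holes arise, all in the first pass.

We fill the holes with spare leaves. During the second pass, go through all non-special $y\in P'$ with parents before children. If $y$ is one of the vertices being processed, place it and then move as many of its spare leaves as possible to holes that have no $F$-edge to its host. If not, move as many as possible to arbitrary holes. At the end do the same for the special vertices of $P'$, which can use any hole. If a hole survived, there would have been more than $\ell(y^*)$ holes at each non-special $y$, so every $y\in P'$ would have filled at least $\ell(y)/2$ holes. This is impossible since $\eps L/100>2\sqrt{\gamma_2}L$.

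Delete from $A$ the $O(\sqrt{\gamma_2}n)$ vertices that were moved, or are equal or adjacent to a special vertex, or are adjacent to a moved leaf. Say that a host $v$ \emph{accepts} $a\in A$ if $v$ has no $F$-edge to the hosts of the neighbours of $a$. By (i) and averaging, the conditions above exclude at most $\alpha^2n/2$ hosts of $B$ at each step. By (ii), each randomly placed vertex therefore lands on a non-neighbour of $v$ with conditional probability at least $\alpha^2/2$. These events dominate independent trials. Each $a\in A$ has at most $20/\alpha$ neighbours, all of degree at most $n^{0.9}+2$. So by (\ref{mcd}), whp every host accepts at least
$$\tfrac12(\alpha^2/2)^{20/\alpha}\alpha^4n\ge\sqrt q\,n$$
vertices of $A$. Fix such an outcome.

By (\ref{room}) and Proposition~\ref{cover}, at most $N+|U_i|$ vertices of $T$ are outside $W$. Add isolated vertices to make this number exact. Greedily put an accepted vertex of $A$ on each vacant host of $E\cup U_i$. Map all remaining vertices bijectively to the vacant hosts of $B$ so as to use as few edges of $F$ as possible.

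Suppose that an edge of $F$ is used. It has an end $y$ placed by this last bijection, on $v$ say. As $y$ is not fat, (i) shows that $y$ would use no edge of $F$ on all but $O(\gamma_2n)$ hosts of $B$. One of these suitable hosts carries a vertex of $A-y$ that was placed by the bijection and is accepted by $v$. Exchanging the two vertices reduces the number of edges of $F$ used, a contradiction. Thus $T$ is packed.

Only special vertices use edges between $Y$ and $W$, and $O(\sqrt{\gamma_1}n)$ hosts ever receive a special vertex. Every other host meets at most $3\sqrt{\gamma_1}n$ edges of $\cF_0$ that are not inside $W$. A special vertex has degree $o(n)$ or is a hub, so it is non-adjacent to at least $\alpha n/6$ of the plain vertices placed in $B$. The other trees of $\cF_0$ use $O(\gamma_1n)$ edges at its host. Hence (i) and (ii) are maintained.

Finally, pack $\cF_2$ by Claim~\ref{round}, where $D$ consists of the old edges and the edges of $\cF_0$ that meet $B$. The packings of $\cF_1$ and $\cF_2$ use different labels and different path pairs, and both avoid $G$.

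\medskip

{\bf Packing of the star-like and final trees:}
For $w\in W$ let $\Gamma(w)$ consist of the higher hosts joined to $w$ by a loan, and the lower hosts joined to $w$ by an unused pair that is not a loan. Each pair is counted at no more than one of its ends. We claim that
\begin{equation}\label{out}
|\Gamma(w_i)|\ge|T_i|-1,\qquad\text{and}\qquad|\Gamma(w_i)|\ge|T_i|+\gamma_0^3n\quad\text{if }w_i\in W^*.
\end{equation}
By (\ref{room}), there are $|T_i|-1+\rho_i$ hosts lower than $w_i$. The $\rho_i$ early and light trees preceding $T_i$ reduce this number by at most $\rho_i$, apart from their use of the sets $U_k$. For $\cF_1$ and $\cF_2$ this is Claim~\ref{round}(2). A tree of $\cF_0$ charges at most one edge or loan to $w_i$, unless $w_i=f(y)$ for a vertex $y$ with a child outside $Q$. In that case it charges two edges but provides a loan from a higher host. The extra trees, the sets $U_k$ and the hub edges of the final trees cost at most $\gamma_0^4n+o(n)$ more, and only on $W^*$. There (\ref{gain}) applies, which proves (\ref{out}).

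Whp any two hosts of $X_1\cup X_2\cup W$ have at least $\eps^6n$ common neighbours in each of $X_1$ and $X_2$ along unused core pairs. This is because only $O(\sqrt{\gamma_1}n)$ core pairs at each host have been used.

Root each star-like tree $T_i$ at its centre, and put the centre on $w_i$. Call its other vertices \emph{deep}, except for the leaves adjacent to the centre. In a final tree, a vertex is \emph{deep} if it is not a hub and its parent is not a rich hub. Deep vertices will go to $X_2$. Children of rich hubs that are neither hubs nor leaves will go to $X_1$. In each tree these two kinds of vertices and the poor hubs have total degree at most $8\sqrt\alpha n$. The \emph{burden} of a host is the total degree of such vertices placed on it. At most $8\alpha^{1/4}n$ hosts ever have burden $\alpha^{1/4}n$ or more.

We place these vertices with parents before children, and only on hosts of burden less than $2\alpha^{1/4}n$. A deep vertex has at most two placed neighbours. As $\alpha\ll\eps$, it can always be joined to them by unused core pairs, provided that no leaves have yet been attached to those of their hosts that lie in $W$. For a star-like $T_i$, place the deep vertices in this way. Then put the leaves of the centre on hosts of $\Gamma(w_i)$ that $T_i$ does not yet use. There are enough of them by (\ref{out}).

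It remains to pack the final trees, which we do one cell at a time. Let $\Lambda$ be the largest sum of $\deg y+n^{0.7}$ over the rich hubs $y$ of one tree of the cell, or over those on one host of the cell. By Claim~\ref{balance}, for every tree $T$ of the cell,
\begin{equation}\label{last}
\Lambda\le2\eta_0n+\sum_{y\in T\text{ rich}}\deg y.
\end{equation}
Put $\beta_y=(\deg y+n^{0.7})/\Lambda$ and take an independent selection of rich hubs for every host $v$. For a rich hub $y$ on $w$, let $\Gamma_y$ be the set of $v\in\Gamma(w)$ whose selection contains $y$. These sets are disjoint for hubs of the same tree, and for hubs on the same host.

First reveal only the selections for $v\in X_1$. Whp each $|\Gamma_y\cap X_1|$ is $1+o(1)$ times its expectation, and $\Gamma_y\cap X_1$ contains at least $\eps^6(\deg y+n^{0.7})/6$ hosts whose present burden is less than $\alpha^{1/4}n$. Only $O(m)$ of these can reach burden $2\alpha^{1/4}n$ while we treat this cell. At most $\sqrt\alpha\deg y$ children of $y$ are neither hubs nor leaves, so we can put them in $\Gamma_y\cap X_1$. Do this and place the deep vertices, for all trees of the cell.

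Let $y$ be a rich hub of $T$ on $w$. Remove from $\Gamma(w)$ the hosts of the hubs and deep vertices of $T$, and the at most $m$ hosts now joined to $w$ by an edge at a deep vertex. None of these lies in $X_1$. The orders of the trees in a group differ by at most $\eta_0n$, so by (\ref{out}) and (\ref{last}) at least $\Lambda+\gamma_0^3n/2$ hosts remain. Now reveal the other selections. By the Chernoff bound, whp $\Gamma_y$ contains at least $\deg y$ of the remaining hosts, for every $y$. Put the hub leaves of $y$ on those that its other children do not use. This completes the packing.
\end{proof}

\begin{thebibliography}{99}
\itemsep0em

\bibitem{ABCHPT} P. Allen, J. B\"ottcher, D. Clemens, J. Hladk\'y, D. Piguet and A. Taraz. The tree packing conjecture for trees of almost linear maximum degree. arXiv:2106.11720.

\bibitem{BaPa} J. Balogh and C. Palmer. On the tree packing conjecture. \emph{SIAM J. Discrete Math.} 27 (2013), 1995--2006.

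\bibitem{Bo} B. Bollob\'as. Some remarks on packing trees. \emph{Discrete Math.} 46 (1983), 203--204.

\bibitem{handbook} B. Bollob\'as. Extremal graph theory. In \emph{Handbook of Combinatorics}, Elsevier, 1995.

\bibitem{BHPT} J. B\"ottcher, J. Hladk\'y, D. Piguet and A. Taraz. An approximate version of the tree packing conjecture. \emph{Israel J. Math.} 211 (2016), 391--446.

\bibitem{CCG} P. Chalise, A. Clark and E. K. Gnang. A proof of the tree packing conjecture. arXiv:2410.13840.

\bibitem{Ci} M. Cisi\'nski. Online packing of the three largest trees. arXiv:2611.04674.

\bibitem{EGJ} S. Ehard, S. Glock and F. Joos. Pseudorandom hypergraph matchings. \emph{Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{FeSa} A. Ferber and W. Samotij. Packing trees of unbounded degrees in random graphs. \emph{J. London Math. Soc.} 99 (2019), 653--677.

\bibitem{GyLe} A. Gy\'arf\'as and J. Lehel. Packing trees of different order into $K_n$. In \emph{Combinatorics (Keszthely, 1976)}, North-Holland, 1978, 463--469.

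\bibitem{HoBoKa} A. M. Hobbs, B. A. Bourgeois and J. Kasiraj. Packing trees in complete graphs. \emph{Discrete Math.} 67 (1987), 27--42.

\bibitem{JaMo} B. Janzer and R. Montgomery. Packing the largest trees in the tree packing conjecture. \emph{J. Eur. Math. Soc.} (2026), doi:10.4171/JEMS/1794.

\bibitem{JKKO} F. Joos, J. Kim, D. K\"uhn and D. Osthus. Optimal packings of bounded degree trees. \emph{J. Eur. Math. Soc.} 21 (2019), 3573--3647.

\bibitem{KaKa} J. Kahn and P. M. Kayll. Fractional v.\ integral covers in hypergraphs of bounded edge size. \emph{J. Combin. Theory Ser. A} 78 (1997), 199--235.

\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989, 148--188.

\bibitem{RiSc} O. Riordan and A. Scott. A short proof of the Erd\H os--S\'os conjecture. arXiv:2609.15893.

\bibitem{SaSp} N. Sauer and J. Spencer. Edge disjoint placement of graphs. \emph{J. Combin. Theory Ser. B} 25 (1978), 295--302.

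\bibitem{Za} A. \.Zak. Packing large trees of consecutive orders. \emph{Discrete Math.} 340 (2017), 252--263.

\bibitem{ZaLi} S. Zaks and C. L. Liu. Decomposition of graphs into trees. \emph{Congr. Numer.} 19 (1977), 643--654.

\end{thebibliography}

\end{document}
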